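\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\LP}{{\mathrm{LP}}}
\newcommand{\dd}{{\mathrm{d}}}
\newcommand{\sh}{\mathbin{\#}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Denseness of Uniform Localization]{Uniform Localization Is Dense Among Limit-Periodic Schr\"odinger Operators in Dimensions One and Two}
\author{Claude}
\date{Autonomous unpublished manuscript}


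\begin{abstract}
Damanik and Gorodetski proved that pure point spectrum occurs for a dense set of limit-periodic Schr\"odinger operators on $\ell^2(\Z)$. We extend this result to $\ell^2(\Z^2)$, and in both dimensions we strengthen its conclusion to uniform localization: every operator in the hull has a basis of exponentially decaying eigenfunctions, with constants that depend neither on the eigenfunction nor on the operator. The construction also shows that a generic limit-periodic operator on $\ell^2(\Z^2)$ has purely singular continuous spectrum of zero Lebesgue measure.

Some restriction on the dimension is necessary. We show that uniform localization is not dense on $\ell^2(\Z^d)$ when $d \ge 4$.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

The operators studied in this paper act on $\ell^2(\Z^d)$ by
$$
[H_V \psi](x) = \sum_{\|x' - x\|_1 = 1} \psi(x') + V(x) \psi(x),
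$$
where $V : \Z^d \to \R$ is bounded. We write $|x|$ for the maximum norm. A potential is $p$-periodic if it is invariant under $p\Z^d$, and the uniform limits of periodic potentials form the Banach space $\LP(\Z^d)$ of limit-periodic potentials. For $V \in \LP(\Z^d)$, the uniform closure of the set of translates of $V$ is a compact set, $\hull(V)$, on which the spectrum is constant.

We call $H_V$ \emph{uniformly localized}, with constants $C, \gamma > 0$, if it has an orthonormal basis of eigenfunctions $\varphi_j$ such that
\begin{equation}\label{e.ule}
|\varphi_j(x)| \le C e^{-\gamma |x - x_j|}
\end{equation}
for suitable centers $x_j \in \Z^d$. This implies uniform dynamical localization,
\begin{equation}\label{e.udl}
\sup_{t \in \R} \left| \langle \delta_x, e^{-itH_V} \delta_{x'} \rangle \right| \le C' e^{-\gamma |x - x'|/2} \quad \text{for all } x, x' \in \Z^d.
\end{equation}
Uniform localization is much stronger than pure point spectrum. It fails for the Anderson model and for the almost Mathieu operator; see \cite{DJLS96}.

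\subsection{Limit-Periodic Potentials in Dimensions One and Two}

The one-dimensional theory is surveyed in \cite{DF18}. In $\LP(\Z)$, absolutely continuous spectrum is dense, and singular continuous spectrum of zero measure is generic \cite{A09, DGa11a}. Damanik and Gorodetski \cite[Theorem~1.1]{DG16} completed the picture by proving that pure point spectrum is dense. Their theorem is a statement about a single operator rather than its hull, the decay estimates in its proof are subexponential, and the Kunz-Souillard method on which it rests is confined to one dimension. Our main result goes further in all three respects.

\begin{theorem}\label{t.main1}
Let $d \in \{1,2\}$, $V \in \LP(\Z^d)$, and $\varepsilon > 0$. Then there are $\tilde V \in \LP(\Z^d)$ with $\|V - \tilde V\|_\infty < \varepsilon$ and $C, \gamma > 0$ such that, for every $W \in \hull(\tilde V)$, the operator $H_W$ is uniformly localized with constants $C, \gamma$. Moreover, $\sigma(H_{\tilde V})$ has zero Lebesgue measure.
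\end{theorem}

As a consequence, the generic picture from \cite{A09, DGa11a} persists in two dimensions.

\begin{theorem}\label{t.main2}
For $V$ in a dense $G_\delta$ subset of $\LP(\Z^2)$, the spectrum of $H_V$ is a Cantor set of zero Lebesgue measure, and $H_W$ has purely singular continuous spectrum for every $W \in \hull(V)$.
\end{theorem}

Let us compare these statements with earlier work. Uniformly localized limit-periodic operators were found by P\"oschel \cite{P83}, and Damanik and Gan \cite{DGa11b, DGa12} obtained such examples with localization throughout the hull, in every dimension. These constructions require large coupling, so they yield neither small potentials nor denseness. For $d = 1$, Avila and Damanik have shown that a uniformly positive Lyapunov exponent is a dense phenomenon over general base dynamics \cite{AD25}. In that paper they announce joint work with Fillman on the denseness of localization for almost every phase. They have also shown that pure point spectrum is generic in $\ell^\infty(\Z)$ \cite{AD26}, a space in which $\LP(\Z)$ is nowhere dense.

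For $d \ge 2$, limit-periodic potentials that are very well approximated by periodic ones can have intervals in their spectrum \cite{KL10, Kr11}. The limit-periodic examples with Cantor spectrum in \cite{DFG18} are sums of one-dimensional potentials, and \cite{KPS26} obtains Cantor spectrum for monotone quasi-periodic potentials in a perturbative regime. The preprint \cite{OA26}, which we do not use, addresses pure point spectrum on $\Z^2$ for independent uniformly distributed potentials. We are not aware of an earlier denseness result in $\LP(\Z^2)$ for point spectrum, for singular spectrum, or for Cantor spectrum.

The proof of Theorem~\ref{t.main1} traps the particle by a weak electric field rather than by disorder. We start from a periodic potential with a large period, whose bands are therefore narrow. Eigenvalue crossings of Hermitian matrices have codimension three, so for $d \le 2$ one may hope to separate all band functions, and we show that a small change of the potential achieves this. If we now add a slowly varying potential $\Phi$, the bands do not interact, to any order in the slowness parameter. Conservation of energy then keeps each band close to a level set of $\Phi$.

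In two dimensions this is not enough, because a periodic function on the plane always has a level set that percolates. We therefore take $\Phi$ to be affine, with an irrational slope, outside a thin grid. A constant field of this kind stops the motion along the level lines as well, which is the Wannier-Stark effect. For each energy and each band we find a rectangle whose boundary meets the grid only at points forbidden by energy conservation, so that no part of this boundary can be crossed. Afterwards, a much smaller limit-periodic perturbation removes all resonances between distant regions.

\begin{remark}
By \cite[Theorem~1.2]{DG16}, a small limit-periodic perturbation of any bounded $V : \Z \to \R$ can produce pure point spectrum. In that generality uniform localization cannot be achieved. Let $\{W_j\}$ be dense in the unit ball of $\LP(\Z)$, and choose $V$ so that, for each $j$, it equals $-W_j$ on arbitrarily long intervals. For every $W$ in the unit ball, suitable translates of $V + W$ converge pointwise to zero. But \eqref{e.udl} passes to such limits, and it fails for the zero potential.
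\end{remark}

\subsection{Higher Dimensions}

Taking sums $\tilde V(x_1) + \cdots + \tilde V(x_d)$, we obtain from Theorem~\ref{t.main1} arbitrarily small limit-periodic potentials with uniform localization in every dimension. Denseness, however, eventually fails.

\begin{theorem}\label{t.main3}
For every $d \ge 4$, there are a periodic $V : \Z^d \to \R$ and $\varepsilon > 0$ such that no $H_W$ with $\|W - V\|_\infty < \varepsilon$ is uniformly localized.
\end{theorem}

The obstruction is a second Chern number. It is well known that Chern numbers obstruct localized bases; see \cite{LT22, MMP20, MR22} and references therein. What has to be shown here is that a real scalar potential can produce such a number. Our methods leave the following open.

\begin{question}
Is uniform localization dense in $\LP(\Z^3)$? Is pure point spectrum dense in $\LP(\Z^d)$ for $d \ge 3$?
\end{question}

\subsection{Decoupling and Separation}

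Theorem~\ref{t.main1} is derived from two statements. A cube is a set $\Lambda_r(x) = \{ x' \in \Z^d : |x' - x| \le r \}$, and $H_\Lambda$ denotes the restriction of $H = H_V$ to $\ell^2(\Lambda)$. Given an integer $\ell \ge 100$, put $L_s = \ell^{2^s}$ for $s \ge 0$ and consider the following conditions on $V$.

\begin{itemize}
\item[(A)] For every $E \in \sigma(H)$, every solution $u : \Z^d \to \C$ of $Hu = Eu$, and every $x \in \Z^d$,
$$
\dist \big( E, \sigma(H_{\Lambda_\ell(x)}) \big) \, |u(x)| \le \ell^{-500} \max_{\Lambda_\ell(x)} |u|.
$$
\item[(B)] For every $s \ge 1$ and all cubes $\Lambda, \Lambda'$ with $\dist(\Lambda, \Lambda') \ge \ell$ and $\diam(\Lambda \cup \Lambda') \le L_s$,
$$
\dist \big( \sigma(H_\Lambda), \sigma(H_{\Lambda'}) \big) \ge 2 L_s^{-36}.
$$
\end{itemize}

\begin{theorem}\label{t.crit}
Let $d \in \{1,2\}$. If a bounded potential $V$ satisfies {\rm (A)} and {\rm (B)}, then $H_V$ is uniformly localized, with constants that depend only on $\ell$.
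\end{theorem}

This is a deterministic form of the multiscale analysis of von Dreifus and Klein \cite{vDK89}. Condition (B) is a relative of the distality condition in \cite{P83}. The idea of enforcing such a condition for all phases by a hierarchical random perturbation was used, at large coupling, by Chulaevsky \cite{Ch14}. The main new ingredient is the next theorem, which takes the place of large coupling.

\begin{theorem}\label{t.decouple}
Let $d \in \{1,2\}$, let $V$ be periodic, and let $\varepsilon > 0$. There is $\delta > 0$ such that the following holds for infinitely many positive integers $Q$. There are a $Q$-periodic $V_*$ with $\|V_* - V\|_\infty < \varepsilon$ and a function $\beta : \Z^d \to [0,1]$, supported in $[-Q,2Q]^d$ and obeying $\sum_{i \in \Z^d} \beta(\cdot - Qi) = 1$, such that every potential
\begin{equation}\label{e.family}
V_\omega = V_* + \sum_{i \in \Z^d} \omega_i \, \beta(\cdot - Qi), \qquad \omega \in [-\delta,\delta]^{\Z^d},
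\end{equation}
satisfies {\rm (A)} with $\ell = 5Q$.
\end{theorem}

We prove Theorem~\ref{t.crit} in Section~\ref{s.crit} and Theorem~\ref{t.decouple} in Section~\ref{s.decouple}. They are combined in Section~\ref{s.lp} to give Theorems~\ref{t.main1} and \ref{t.main2}. Section~\ref{s.high} contains the proof of Theorem~\ref{t.main3}.

\section{A Criterion for Uniform Localization}\label{s.crit}

We first recall from \cite{DJLS96} why \eqref{e.ule} implies \eqref{e.udl}. There is $r = r(C,\gamma)$ such that each $\varphi_j$ has at least half of its squared norm in $\Lambda_r(x_j)$. Since $\sum_j |\varphi_j(x)|^2 = 1$, no site is the center of more than $2(2r+1)^d$ of the $\varphi_j$. Summing over the centers bounds $\sum_j |\varphi_j(x) \varphi_j(x')|$ by the right-hand side of \eqref{e.udl}.

\begin{proof}[Proof of Theorem~\ref{t.crit}]
Set $\rho_0 = \ell^{-300}$ and $\rho_{s+1} = \rho_s^{L_s - 10}$. Since $L_{s+1} = L_s^2$, induction gives
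$$
\rho_s \le L_s^{-300} \quad \text{and} \quad \rho_s \le e^{-3\gamma L_s}, \quad \text{where } \gamma = \frac{100 \log \ell}{\ell} \prod_{s \ge 0} \Big( 1 - \frac{10}{L_s} \Big) > 0.
$$
Fix $E \in \sigma(H)$ and a solution $u$ of $Hu = Eu$. Call a site $x$ \emph{$s$-good} if $|u(x)| \le \rho_s \max_{\Lambda_{L_s}(x)} |u|$, and \emph{$s$-bad} otherwise. We claim that
\begin{equation}\label{e.claim}
4 L_s \le |x - x'| \le 20 L_{s+1} \quad \Longrightarrow \quad x \text{ or } x' \text{ is $s$-good}.
\end{equation}

For $s = 0$, apply (B) at scale $L_2$ to $\Lambda_\ell(x)$ and $\Lambda_\ell(x')$. The spectrum of one of these cubes is at distance at least $\ell^{-144}$ from $E$, and its center is $0$-good by (A).

Assume \eqref{e.claim} for $s$, write $L = L_s$, and let $4L^2 \le |x - x'| \le 20 L^4$. If all sites of $\Lambda_{L^2}(x)$ are $s$-good, then $L$ iterations show that $x$ is $(s+1)$-good, and likewise for $x'$. So suppose that $z \in \Lambda_{L^2}(x)$ and $z' \in \Lambda_{L^2}(x')$ are $s$-bad. Condition (B) at scale $L_{s+3} = L^8$ applies to $\Lambda_{4L}(z)$ and $\Lambda_{4L}(z')$. By symmetry we may therefore assume that $B = \Lambda_{4L}(z)$ obeys $\dist(E, \sigma(H_B)) \ge L^{-288}$.

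By the induction hypothesis, the sites of $\Lambda_{L^2}(x) \setminus B$ are $s$-good, and so are the sites of the outer boundary $\partial B$. The vector $(H_B - E)(u|_B)$ has norm at most $2(8L+1) \max_{\partial B} |u|$. Hence
\begin{equation}\label{e.badbox}
\max_B |u| \le L^{290} \max_{\partial B} |u| \le L^{290} \rho_s \max_{\Lambda_{6L}(z)} |u| \le \frac12 \max_{\Lambda_{6L}(z)} |u|.
\end{equation}
Let $\mu(r) = \max_{\Lambda_r(x)} |u|$ and consider $r = 0, L, \ldots, L^2 - L$. If $r < |z - x| - 4L$, then $\Lambda_r(x)$ misses $B$. If $r \ge |z - x| + 6L$, then $\max_B |u| \le \mu(r)/2$ by \eqref{e.badbox}. In both cases $\mu(r)$ vanishes or is attained at an $s$-good site, so that $\mu(r) \le \rho_s \, \mu(r + L)$. At most ten values of $r$ remain, and for them we use $\mu(r) \le \mu(r+L)$. Thus $|u(x)| \le \rho_s^{L - 10} \mu(L^2)$, which says that $x$ is $(s+1)$-good. This proves \eqref{e.claim}.

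Suppose now that $x_0$ is $s$-bad for all $s \ge s_0$, and let $r = |x - x_0| \ge 10 L_{s_0}$. Choose $s$ with $10 L_s \le r < 10 L_{s+1}$. By \eqref{e.claim}, all sites within distance $r/2$ of $x$ are $s$-good. Iterating $\lfloor r/(2L_s) \rfloor \ge r/(3L_s)$ times, we find
\begin{equation}\label{e.decay}
|u(x)| \le e^{-\gamma r} \max_{\Lambda_{r/2}(x)} |u|.
\end{equation}

If $u$ is polynomially bounded and $u(x_0) \ne 0$, then $x_0$ is $s$-bad for all large $s$, and \eqref{e.decay} gives $u \in \ell^2(\Z^d)$. By Schnol's theorem \cite[Section~7]{Ki08}, every spectral measure is carried by the set of energies that admit a non-zero polynomially bounded solution. Hence $H$ has pure point spectrum. Finally, if $u$ is a normalized eigenfunction, a site $x_0$ at which $|u|$ is maximal is $s$-bad for all $s \ge 0$. Then \eqref{e.decay} yields \eqref{e.ule} with $C = e^{10 \gamma \ell}$.
\end{proof}

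\section{Decoupling by Slowly Varying Potentials}\label{s.decouple}

This section is devoted to Theorem~\ref{t.decouple}.

\subsection{Simple and Narrow Bands}

Let $p \ge 20$ and $N = p^d$. Writing $x = pn + a$ with $a \in \{0, \ldots, p-1\}^d$, we identify $\ell^2(\Z^d)$ with $\ell^2(\Z^d, \C^N)$, and we call $n$ the cell of $x$. If $V$ is $p$-periodic, then $[H_V \psi](n) = \sum_r A_r \psi(n + r)$, and we set
$$
A_V(k) = \sum_r A_r e^{i r \cdot k}, \qquad k \in \T^d = (\R / 2\pi\Z)^d.
$$
This Hermitian matrix is indexed by the sites of the graph $(\Z/p\Z)^d$ and has diagonal $V \in \R^N$. An edge carries the entry $e^{\pm i k_l}$ if it crosses the boundary of the cell in direction $l$, and the entry $1$ otherwise.

For $k \in [-\pi,\pi]^d$, conjugation by $\diag(e^{i k \cdot a/p})$ turns all entries in direction $l$ into $e^{\pm i k_l/p}$. For $d \le 2$, the eigenvalues $E_1(k) \le \cdots \le E_N(k)$ therefore obey
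\begin{equation}\label{e.narrow}
|E_j(k) - E_j(0)| \le w := 4\pi/p.
\end{equation}

To separate the eigenvalues we need an elementary observation.

\begin{lemma}\label{l.cycle}
Any three sites of $(\Z/p\Z)^2$ lie on a cycle without chords that winds once around one coordinate direction and does not wind around the other.
\end{lemma}

\begin{proof}
After a translation, the sites $(a_i,b_i)$ lie in $[2,p-4]^2$. Order them so that $a_1 \le a_2 \le a_3$. If $a_3 - a_1 \ge 2$, join the points
$$
(0,b_1), \ (a_1,b_1), \ (a_1,b_2), \ (a_3,b_2), \ (a_3,b_3), \ (p,b_3), \ (p,b_1)
$$
by straight segments. This cycle contains the three sites. It meets each column in an interval, which is a single site except possibly in the pairwise non-adjacent columns $0, a_1, a_3$. Hence it has no chords. If two of the $b_i$ differ by at least $2$, exchange the coordinates. In the remaining case the sites are, up to a reflection, $(a,b \pm 1)$, $(a,b)$, $(a+1,b)$, and we use the cycle constructed from $(a,b \pm 1)$, $(a,b)$, $(a+2,b)$.
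\end{proof}

\begin{prop}\label{p.simple}
Let $d \in \{1,2\}$. For a dense set of $V \in \R^N$, the matrix $A_V(k)$ has simple spectrum for every $k \in \T^d$.
\end{prop}

\begin{proof}
We regard $\T^d$ as a product of unit circles, so that all sets below are semialgebraic; see \cite[Chapter~4]{vdD98} for their dimension theory. Let
$$
Z_k = \{ V \in \R^N : \dim \ker A_V(k) \ge 2 \}.
$$
If $\dim Z_k \ge N - \nu$, then there is a set $S$ of $\nu$ sites such that the projection of $Z_k$ to $\R^{S^c}$ has non-empty interior. Let $M$ be the Schur complement of $A_V(k)$ on $S$, which is defined for $v = V|_{S^c}$ outside a proper algebraic subset. The matrix $M$ is Hermitian, its kernel has the same dimension as that of $A_V(k)$, and its off-diagonal entries are rational functions of $v$ alone.

We test these functions as follows. Let $\Gamma$ be a chordless path joining the two sites of $S$ (if $\nu = 2$) or a chordless cycle through $S$ (if $\nu = 3$). Put $v = 3$ on $\Gamma \setminus S$ and $v = \lambda$ off $\Gamma$. As $\lambda \to \infty$, $M$ converges to the Schur complement of the restriction of $A_V(k)$ to $\Gamma$. By Cramer's rule, each off-diagonal entry of this limit is a non-zero real number times the product of the entries of $A_V(k)$ along the corresponding arc of $\Gamma$.

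If $\dim Z_k \ge N - 2$, take $\nu = 2$. A two-dimensional kernel forces $M = 0$, so $M_{12}$ vanishes on an open set and hence identically. Taking a shortest path for $\Gamma$ gives a contradiction. Thus $\dim Z_k \le N - 3$ for every $k$.

Next let $d = 2$ and $k_1, k_2 \notin \pi\Z$. If $\dim Z_k \ge N - 3$, take $\nu = 3$. A Hermitian matrix of rank at most one has $M_{12} M_{23} M_{31} \in \R$, so this product is real on an open set and hence identically. For the cycle from Lemma~\ref{l.cycle}, however, it converges to a non-zero real multiple of $e^{\pm i k_1}$ or $e^{\pm i k_2}$. Thus $\dim Z_k \le N - 4$ for $k$ outside a one-dimensional set.

In both dimensions it follows that $Z = \{ (V,k) : V \in Z_k \}$ has dimension at most $N - 2$. The potentials for which some $A_V(k)$ has a multiple eigenvalue form the image of $Z \times \R$ under $(V,k,E) \mapsto V + E$. This image has dimension at most $N-1$.
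\end{proof}

\subsection{The Slowly Varying Potential}

From now on we write the argument for $d = 2$. For $d = 1$, delete the second coordinate everywhere and take $m = 1$ below.

Let $V$ and $\varepsilon$ be as in Theorem~\ref{t.decouple}, and let $\eta = 10^{-3}$. Choose a period $p \ge 20$ of $V$ so large that $5w \le \eta \varepsilon$. By Proposition~\ref{p.simple} there is a $p$-periodic $V_1$ with $\|V_1 - V\|_\infty < \varepsilon$ such that $A(k) = A_{V_1}(k)$ always has simple spectrum. Its eigenvalues $E_j(k)$ and eigenprojections are then smooth. Since $A(-k) = \overline{A(k)}$, each eigenline bundle has Chern number zero and is trivial; compare \cite{Pa07}. Thus there is a smooth unitary matrix function $U_0$ on $\T^2$ with $U_0^{-1} A U_0 = \diag(E_j)$.

For a positive integer $m$, let $J = \diag(1, 1/m)$. We write $\langle e \rangle$ for the mean of a function $e$ on $\T^2$.

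\begin{lemma}\label{l.cohom}
Let $F = \varepsilon(\pm 1, \pm \sqrt2)$. For every $e \in C^\infty(\T^2)$, the equation
\begin{equation}\label{e.cohom}
F \cdot J \nabla \theta = e - \langle e \rangle
\end{equation}
has a unique smooth solution with mean zero. If $m$ is large enough, then the solutions for $e = E_1, \ldots, E_N$ obey $|J \nabla \theta| \le \eta$ everywhere.
\end{lemma}

\begin{proof}
We have $|a + b\sqrt2| \ge 1/(4|b|)$ for integers $a$ and $b \ne 0$. Hence $m |F \cdot Jr| \ge \varepsilon/(4|r|)$ for $r \in \Z^2 \setminus \{0\}$, and $\hat\theta(r) = \hat e(r)/(i F \cdot Jr)$ defines the solution. It is real if $e$ is.

Let $e = E_j$ and consider the Fourier series of $m^{-1} \partial_2 \theta$. The terms with $r_1 = 0$ add up to
$$
\pm \frac{1}{\varepsilon\sqrt2} \Big( \frac{1}{2\pi} \int e \, dk_1 - \langle e \rangle \Big),
$$
which is bounded by $\sqrt2 w/\varepsilon$ in view of \eqref{e.narrow}. Each term with $r_1 \ne 0$ is bounded by $4 |r|^2 |\hat e(r)|/\varepsilon$ and tends to zero as $m \to \infty$. By dominated convergence, $m^{-1} |\partial_2 \theta| \le 2w/\varepsilon$ for large $m$. Now \eqref{e.cohom} gives $\varepsilon |\partial_1 \theta| \le 2w + 2\sqrt2 w \le \eta \varepsilon$.
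\end{proof}

Fix $m$ so that this bound holds for all four choices of $F$. Let $f$ and $\zeta$ be the convolutions of $\dist(\cdot, 2\Z)$ and of the indicator function of $[0,1]$ with a smooth even probability density supported in $[-\eta,\eta]$. The functions $\zeta_i(y) = \zeta(y_1 - i_1) \zeta(y_2 - i_2)$, $i \in \Z^2$, form a partition of unity on $\R^2$, and $\zeta_i = 1$ on the \emph{patch} $P_i = i + (\eta, 1 - \eta)^2$. For real numbers $c_i$ with $|c_i| \le \eta\varepsilon$, set
$$
\Phi(y) = \varepsilon \big( f(y_1) + \sqrt2 f(y_2) \big) + \sum_{i \in \Z^2} c_i \zeta_i(y).
$$
On each patch, $\Phi$ is affine with gradient $\varepsilon(\pm 1, \pm\sqrt2)$. For a large integer $q$ and $h = 1/q$, we will prove (A) for the operator $H$ with potential
\begin{equation}\label{e.slow}
V_1(x) + \Phi(hJn), \quad \text{where $n$ is the cell of $x$}.
\end{equation}
The spectra of all these operators lie in a fixed compact interval $\Sigma$. All bounds in the rest of this section are uniform in $(c_i)$ and in $E \in \Sigma$. They may depend on $\varepsilon$, $V_1$, and $m$, but not on $q$.

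\subsection{An Almost Conserved Cutoff}

A \emph{symbol} is a formal series $a = \sum_{\nu \ge 0} h^\nu a_\nu(y,k)$ whose coefficients are smooth scalar or $N \times N$ matrix functions on $\R^2 \times \T^2$, bounded together with all derivatives. No convergence is required. Symbols form an associative algebra under the usual composition product
\begin{equation}\label{e.sharp}
a \sh b = \sum_{\alpha} \frac{(-ih)^{\alpha_1 + \alpha_2}}{\alpha!} \, \big( (J\nabla_k)^\alpha a \big) \big( \partial_y^\alpha b \big).
\end{equation}
This product is local in $y$, and it makes sense for unbounded smooth coefficients as well. A symbol is invertible if $a_0$ has a bounded inverse. The symbol of $H$ is $\mathcal H = A(k) + \Phi(y)$.

The first lemma is the familiar adiabatic decoupling of isolated bands; compare \cite{N91, PST03}. We include the proof because we need the last assertion.

\begin{lemma}\label{l.diag}
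There are an invertible symbol $U$ and a diagonal symbol $D = \diag(D^1, \ldots, D^N)$ with $\mathcal H \sh U = U \sh D$ and $D^j_0 = E_j(k) + \Phi(y)$. On each patch, the coefficients $D_\nu$ with $\nu \ge 1$ do not depend on $y$.
\end{lemma}

\begin{proof}
At order zero, take $U_0$ as above. At order $\nu \ge 1$ the equation reads
$$
\mathcal H U_\nu - U_\nu D_0 - U_0 D_\nu = R_\nu,
$$
where $R_\nu$ is a polynomial in $A$, the coefficients of $U$ and $D$ of order less than $\nu$, and their derivatives. In $R_\nu$, the coefficient $D_0$ occurs only with at least one $y$-derivative. The scalar $\Phi$ cancels on the left, and with $U_\nu = U_0 B_\nu$ we obtain
$$
[\diag(E_j), B_\nu] - D_\nu = U_0^{-1} R_\nu.
$$
The diagonal part determines $D_\nu$. Since the $E_j(k)$ are distinct, the remaining entries determine an off-diagonal $B_\nu$. On a patch $\nabla \Phi$ is constant, so by induction $R_\nu$, $U_\nu$, and $D_\nu$ are independent of $y$ there.
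\end{proof}

The second lemma expresses Wannier-Stark localization: in a constant field, any cutoff function can be deformed into a conserved one.

\begin{lemma}\label{l.stark}
Let $g \in C_c^\infty(\R^2)$, $1 \le j \le N$, and $i \in \Z^2$. There is a scalar symbol $\chi^i$ such that $D^j \sh \chi^i = \chi^i \sh D^j$ on $P_i$, and such that $\chi^i(y,k) = g(y)$ whenever $g$ is constant near $\{ y' : |y' - y| \le \eta \}$.
\end{lemma}

\begin{proof}
On $P_i$ we have $D^j = F \cdot y + e(k)$, where $e = \sum h^\nu e_\nu(k)$ and $e_0 - E_j$ is constant. Solve \eqref{e.cohom} order by order to obtain $\theta = \sum h^\nu \theta_\nu$. Then $\theta_0$ is real and $|J \nabla \theta_0| \le \eta$. For $\xi \in \R^2$, Taylor expansion in $h$ defines the formal series
\begin{align*}
\phi_\xi & = \exp \Big( i \xi \cdot y + \frac{i}{h} \big( \theta(k + hJ\xi) - \theta(k) \big) \Big) \\
& = e^{i \xi \cdot (y + J \nabla \theta_0(k))} \sum_{\nu \ge 0} h^\nu G_\nu(k,\xi).
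\end{align*}
Here $G_0 = 1$, and for $\nu \ge 1$, $G_\nu$ is a polynomial in $\xi$ without constant term. By \eqref{e.sharp} and \eqref{e.cohom},
\begin{align*}
(F \cdot y + e) \sh \phi_\xi & = \big( F \cdot y + e(k + hJ\xi) \big) \phi_\xi, \\
\phi_\xi \sh (F \cdot y + e) & = \big( F \cdot y + e(k) \big) \phi_\xi - i h F \cdot J \nabla_k \phi_\xi = \big( F \cdot y + e(k + hJ\xi) \big) \phi_\xi.
\end{align*}
Write $g(y) = \int \hat g(\xi) e^{i \xi \cdot y} \, d\xi$ and define $\chi^i = \int \hat g(\xi) \phi_\xi \, d\xi$ order by order. This symbol commutes with $F \cdot y + e$. Its coefficients are
$$
\chi^i_\nu(y,k) = \big[ G_\nu(k, -i\nabla) g \big] \big( y + J \nabla \theta_0(k) \big),
$$
which gives the second assertion.
\end{proof}

We now glue these cutoffs. The errors will sit where the band cannot have energy $E$, and there they can be divided out.

\begin{prop}\label{p.cutoff}
For every $E \in \Sigma$, there are symbols $K, K'$ that vanish for $|y| \ge 3$ such that $K = I$ for $|y| \le 2$ and
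\begin{equation}\label{e.intertwine}
(\mathcal H - E) \sh K = K' \sh (\mathcal H - E).
\end{equation}
\end{prop}

\begin{proof}
Fix $j$. The sets $\{a, a + \sqrt2\}$ for $a = \frac14$ and $a = \frac34$ are more than $\frac14$ apart, and the same is true of the sets $\{ \sqrt2 a, \sqrt2 a + 1 \}$. We can therefore choose $a_1, a_2 \in \{\frac14, \frac34\}$ so that $(E - E_j(0))/\varepsilon$ is at distance at least $\frac18$ from each of the numbers
\begin{equation}\label{e.four}
a_1, \quad a_1 + \sqrt2, \quad \sqrt2 a_2, \quad \sqrt2 a_2 + 1.
\end{equation}
Let $R = \{ y : |y_1| \le 2 + a_1, \ |y_2| \le 2 + a_2 \}$. Let $g$ be a smooth function, fixed in advance for each of the four rectangles, that equals $1$ on $R$ and vanishes outside the $\eta$-neighborhood of $R$. With $\chi^i$ from Lemma~\ref{l.stark}, put
$$
\chi = \sum_{i \in \Z^2} \zeta_i \chi^i, \qquad \kappa = D^j \sh \chi - \chi \sh D^j,
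$$
where $\zeta_i \chi^i$ is the pointwise product.

Let $Y$ be the closed $2\eta$-neighborhood of $\partial R$. Off $Y$, every $\chi^i$, and hence $\chi$, equals the indicator function of $R$, so $\kappa$ vanishes there. On $P_i$ we have $\chi = \chi^i$, so $\kappa$ vanishes there as well. Thus $\kappa$ is supported over the compact set $Y' = Y \setminus \bigcup_i P_i$. (If $d = 1$, this set is empty.)

A point of $Y'$ has one coordinate $y_l$ within $2\eta$ of $\pm(2 + a_l)$, and its other coordinate must then be within $\eta$ of an integer. On the $\eta$-neighborhood of $Y'$, the function $\Phi/\varepsilon$ is consequently within $9\eta$ of one of the numbers \eqref{e.four}. Together with \eqref{e.narrow}, this gives
$$
|D^j_0 - E| = |E_j(k) + \Phi(y) - E| \ge \varepsilon \big( \tfrac18 - 10\eta \big) \ge \tfrac{\varepsilon}{10}
$$
on that neighborhood, for all $k$. We can therefore solve $b \sh (D^j - E) = \kappa$ by a symbol $b$ supported over $Y'$. Indeed, at order $\nu$ this equation prescribes $b_\nu (D^j_0 - E)$ as $\kappa_\nu$ plus terms that are linear in $b_0, \ldots, b_{\nu-1}$ and their $k$-derivatives. We obtain
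$$
(D^j - E) \sh \chi = (\chi + b) \sh (D^j - E).
$$

Carry this out for every $j$, denote the results by $\chi^{(j)}$ and $b^{(j)}$, and set
$$
K = U \sh \diag(\chi^{(j)}) \sh U^{-1}, \qquad K' = U \sh \diag(\chi^{(j)} + b^{(j)}) \sh U^{-1}.
$$
Then \eqref{e.intertwine} follows from Lemma~\ref{l.diag}, and the other assertions follow from locality. The bounds on the coefficients are uniform because each derivative of $\Phi$ is uniformly bounded and only finitely many $F$ and $g$ occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.decouple}]
For a coefficient $a(y,k) = \sum_r \hat a(y,r) e^{i r \cdot k}$ of a symbol, define an operator on $\ell^\infty(\Z^2, \C^N)$ by
$$
[\Op(a) \psi](n) = \sum_r \hat a(hJn, r) \psi(n + r).
$$
Then $\Op(\mathcal H) = H$. The functions $\hat a(y,r)$ and their $y$-derivatives decay faster than any power of $|r|$, uniformly in $y$, so $\Op(a)$ is bounded uniformly in $h$. Moreover,
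$$
\Op(a) \Op(b) = \Op \Big( \sum_r \hat a(y,r) e^{i r \cdot k} \, b(y + hJr, k) \Big).
$$
By Taylor's formula, this agrees with the quantization of the terms of order less than $M$ in \eqref{e.sharp}, up to an error of norm $O(h^M)$.

Let $M = 502$ and $\mathcal K = \sum_{\nu < M} h^\nu \Op(K_\nu)$, and define $\mathcal K'$ in the same way. By \eqref{e.intertwine},
\begin{equation}\label{e.opid}
(H - E) \mathcal K = \mathcal K' (H - E) + O(h^M).
\end{equation}

Set $Q = 2pmq$ and $\ell = 5Q$. Let $Hu = Eu$ with $E \in \Sigma$, and let $x \in \Z^2$. Translating $y$ by a vector in $2\Z^2$ only permutes the $c_i$, so we may assume that the cell of $x$ obeys $|hJn| \le 1$. The cube $\Lambda = \Lambda_\ell(x)$ then contains all cells with $|hJn| \le 5$. Let $v$ be equal to $u$ on $\Lambda$ and zero elsewhere, and put $\psi = \mathcal K v$. By the properties of $K$, the vector $\psi$ is supported in $\Lambda$ and $\psi(x) = u(x)$.

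The vector $(H - E)v$ vanishes on the cells with $|hJn| \le 4$, while $K'$ vanishes for $|y| \ge 3$. Only Fourier coefficients with $|r| \ge q$ contribute to $\mathcal K'(H - E)v$, which is therefore $O(h^M) \|v\|_\infty$. By \eqref{e.opid}, the same bound holds for $(H - E)\psi$. Hence, with a constant $C_0$ independent of $q$,
$$
\dist(E, \sigma(H_\Lambda)) \, |u(x)| \le \| (H_\Lambda - E) \psi \|_2 \le C_0 (2\ell + 1) h^M \max_\Lambda |u|.
$$
As $h = 10pm/\ell$, condition (A) holds for all potentials \eqref{e.slow} once $q$ is large.

Let $V_*$ be the potential \eqref{e.slow} with all $c_i = 0$. It is $Q$-periodic and obeys $\|V_* - V\|_\infty < 4\varepsilon$. Let $\delta = \eta\varepsilon$, and let $\beta(x)$ be the sum of $\zeta_i(hJn)$ over $i \in \{0, \ldots, 2m-1\} \times \{0,1\}$. Translation by $Q\Z^2$ moves $hJn$ by $2m\Z \times 2\Z$. Thus $\beta$ has the required properties, and every potential \eqref{e.family} is of the form \eqref{e.slow}. Since $\varepsilon$ was arbitrary, the theorem follows.
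\end{proof}

\section{Applications to Limit-Periodic Potentials}\label{s.lp}

To prove Theorem~\ref{t.main1}, it remains to find a limit-periodic member of the family \eqref{e.family} that satisfies (B). We keep the notation of Theorem~\ref{t.decouple}, with $\ell = 5Q \ge 100$.

\begin{prop}\label{p.sep}
There are $L_s$-periodic sequences $\omega^s : \Z^d \to [0, L_s^{-18}]$, $s \ge 1$, such that $V_\omega$ satisfies {\rm (B)} for $\omega = \sum_{s \ge 1} \omega^s$.
\end{prop}

\begin{proof}
Suppose that $\omega^1, \ldots, \omega^{s-1}$ have been chosen, and write $L = L_s$. Pick the $L^d$ values of $\omega^s$ independently and uniformly from $[0, L^{-18}]$. The potential $V^s = V_{\omega^1 + \cdots + \omega^s}$ is $QL$-periodic and hence $L^2$-periodic.

Let $\Lambda, \Lambda'$ be as in (B), and let $I, I'$ be the sets of $i$ for which the support of $\beta(\cdot - Qi)$ meets $\Lambda$ and $\Lambda'$, respectively. These sets are disjoint because $3Q < \ell$. Their union has diameter at most $L/Q + 3 < L$, so its elements are distinct modulo $L$. Adding a number $t$ to the variables $\omega^s_i$, $i \in I$, therefore shifts all eigenvalues on $\Lambda$ by $t$ and leaves those on $\Lambda'$ unchanged.

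Consider the event that, for the potential $V^s$, the $a$-th eigenvalue on $\Lambda$ and the $b$-th eigenvalue on $\Lambda'$ differ by less than $L^{-35}$. On each line in the direction just described, this event confines $t$ to an interval of length $2L^{-35}$. The parameter cube is swept out by such lines issuing from the faces $\{ \omega^s_i = 0 \}$, $i \in I$. So the event has probability at most $2 |I| L^{-35} L^{18} \le 2L^{-15}$.

Modulo $L^2 \Z^d$, there are at most $L^4 (2L+1)^2$ choices for the two centers, $(L/2 + 1)^2$ for the radii, and $(L+1)^4$ for $(a,b)$. The product of these numbers is less than $L^{13}$. Hence we can choose $\omega^s$ so that none of the events occurs. Finally,
\begin{equation}\label{e.tail}
\|V_\omega - V^s\|_\infty \le \sum_{s' > s} L_{s'}^{-18} \le 2 L_s^{-36},
\end{equation}
so for $V_\omega$ the two spectra are at distance at least $L^{-35} - 4L^{-36} \ge 2L^{-36}$.
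\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main1}]
We may assume that $V$ is periodic. Apply Theorem~\ref{t.decouple} with $\varepsilon/2$ in place of $\varepsilon$, and with $Q \ge 20$ so large that $2\ell^{-36} < \min\{\delta, \varepsilon/2\}$. The sequence $\omega$ from Proposition~\ref{p.sep} obeys $\|\omega\|_\infty \le 2\ell^{-36}$. The potential $\tilde V = V_\omega$ is limit-periodic by \eqref{e.tail}, and $\|\tilde V - V\|_\infty < \varepsilon$.

Condition (B) is preserved by translations and uniform limits, so it holds on $\hull(\tilde V)$. The family \eqref{e.family} is invariant under $Q\Z^d$ and compact with respect to pointwise convergence. Hence every $W \in \hull(\tilde V)$ is a translate of a member of this family and satisfies (A). Theorem~\ref{t.crit} now shows that all $H_W$ are uniformly localized with the same constants.

Truncating the eigenfunctions, we see that for large $s$, every eigenvalue of $H_{\tilde V}$ is within $L_s^{-36}$ of the spectrum of $H_{\tilde V}$ on some cube of radius $L_s$. The restrictions of $H_{V^s}$ to such cubes have at most $L_s^4 (2L_s + 1)^2$ eigenvalues altogether. By \eqref{e.tail}, the closed intervals of radius $3L_s^{-36}$ about these points cover the eigenvalues of $H_{\tilde V}$, and hence its spectrum. Their total length tends to zero.
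\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main2}]
The Lebesgue measure of $\sigma(H_V)$ is upper semicontinuous in $V$. It thus vanishes on a $G_\delta$ subset of $\LP(\Z^2)$, which is dense by Theorem~\ref{t.main1}. The spectrum has no isolated points, since it is the support of the density of states measure, which has no atoms \cite{DS84}.

It remains to exclude eigenvalues. Let $\mu_W$ be the spectral measure of $H_W$ and $\delta_0$, and set
$$
\alpha(V) = \sup \{ \mu_W(\{E\}) : W \in \hull(V), \ E \in \R \}.
$$
Suppose that $V_n \to V$, $W_n \in \hull(V_n)$, and $E_n \in \sigma(H_{V_n})$. Along a subsequence, $W_n \to W \in \hull(V)$ and $E_n \to E$, and weak convergence gives $\mu_W(\{E\}) \ge \limsup \mu_{W_n}(\{E_n\})$. So $\alpha$ is upper semicontinuous.

For periodic $V$ and any $E$, $\det(A_V(k) - E)$ is a Laurent polynomial in $e^{ik_1}$ with leading coefficient $\pm 1$. It is non-zero for almost every $k$, so $H_V$ has no eigenvalues and $\alpha(V) = 0$. Therefore $\alpha$ vanishes on a dense $G_\delta$ set. As hulls are translation invariant, $\alpha(V) = 0$ implies that no $H_W$ with $W \in \hull(V)$ has an eigenvalue. Intersecting the two $G_\delta$ sets completes the proof.
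\end{proof}

\section{An Obstruction in Higher Dimensions}\label{s.high}

Let $d \ge 4$. We use the non-commutative second Chern number; see \cite{PS16} for background. Let $\mathcal A$ be the algebra of operators $T$ on $\ell^2(\Z^d, \C^N)$ with $\|T(n,n')\| \le C e^{-c|n - n'|}$ for some $C, c > 0$. Let $\tau(T)$ be the limit, along a fixed free ultrafilter, of the averages of $\operatorname{tr} T(n,n)$ over $\Lambda_r(0)$. Then $\tau$ is a trace on $\mathcal A$. If $X_j$ denotes multiplication by $n_j$, then $[X_j,T] \in \mathcal A$ and $\tau([X_j,T]) = 0$ for $T \in \mathcal A$.

Consider forms in anticommuting variables $e_1, \ldots, e_4$ with coefficients in $\mathcal A$, and let $\tau$ act on the coefficient of $e_1 e_2 e_3 e_4$. The map $\dd T = \sum_{j=1}^4 e_j [X_j,T]$ is a graded derivation with $\dd^2 = 0$ and $\tau \circ \dd = 0$. Suppose that $H$ is bounded, self-adjoint, invertible, and of finite range. By the Combes-Thomas estimate, its spectral projection $P$ for $(-\infty,0)$ lies in $\mathcal A$, and we set
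$$
\ch(H) = \tau \big( P (\dd P)^4 \big).
$$
We apply this to Schr\"odinger operators through the cell decomposition from Section~\ref{s.decouple}. The following facts are of a standard kind, and we give the short proofs.

\begin{lemma}\label{l.chern}
Suppose that $\|W - V\|_\infty < \dist(0, \sigma(H_V))$. Then $\ch(H_W) = \ch(H_V)$. If $H_W$ is uniformly localized, this number is zero.
\end{lemma}

\begin{proof}
Along the segment from $V$ to $W$, the projection $P$ is a contour integral of resolvents, so it is differentiable with uniform exponential bounds. Using $\tau \circ \dd = 0$, we write the derivative of $\tau(P(\dd P)^4)$ as a sum of terms $\pm \tau ( (\dd P)^a \dot P (\dd P)^{4-a} )$. Each of the five factors exchanges the ranges of $P$ and $1 - P$, so these traces vanish.

Now assume \eqref{e.ule} for $H_W$. Let $Y_j$ be the operator that multiplies each basis eigenfunction by the $j$-th coordinate of the cell of its center. The $Y_j$ preserve rapidly decaying sequences, and they commute with each other and with $P$. The centers have bounded multiplicity, as noted in Section~\ref{s.crit}, so \eqref{e.ule} gives $X_j - Y_j \in \mathcal A$. Put
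$$
X = \sum_{j=1}^4 X_j e_j, \quad Y = \sum_{j=1}^4 Y_j e_j, \quad B = P(X - Y)P, \quad Z_t = PY + tB.
$$
Since $Y^2 = 0$, the form $F_t = Z_t^2 = t(YB + BY) + t^2 B^2$ has coefficients in $\mathcal A$. We have $F_0 = 0$ and $F_1 = (PXP)^2 = P(\dd P)^2$, so that $\tau(F_1^2) = \ch(H_W)$. As $Z_t$ commutes with $F_t$,
$$
\frac{d}{dt} \tau(F_t^2) = 2 \tau \big( (Z_t B + B Z_t) F_t \big) = 2 \tau \big( Z_t (B F_t) + (B F_t) Z_t \big).
$$
The last expression is a sum of terms $\tau([Y_j + tB_j, T])$ with $T \in P \mathcal A P$, where $B = \sum B_j e_j$. These vanish because $Y_j + tB_j - X_j \in \mathcal A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main3}]
By Lemma~\ref{l.chern}, it suffices to find a periodic $V$ such that $H_V$ is invertible and $\ch(H_V) \ne 0$.

For a translation invariant $H$, the negative eigenspaces of its Fourier transform form a vector bundle over $\T^d$. By the Chern-Weil formula, $\ch(H)$ is a fixed non-zero multiple of the integral of the second Chern character of this bundle over the first four coordinates. An invertible Hermitian form determines its negative bundle up to isomorphism. If we eliminate an invertible block, the negative bundle is therefore the direct sum of those of the block and of the Schur complement. In particular, eliminating a block whose negative bundle is trivial affects neither invertibility nor $\ch$.

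\emph{Step 1: A real model.} Let $\Gamma_0, \ldots, \Gamma_4$ be anticommuting Hermitian unitary $4 \times 4$ matrices. The lattice Dirac operator with Fourier transform
$$
\sum_{j=1}^4 \Gamma_j \sin k_j + \Gamma_0 \Big( 3 - \sum_{j=1}^4 \cos k_j \Big)
$$
is invertible and has second Chern number $\pm 1$; see \cite[Section~2.2]{PS16}. Its complex conjugate has the same value of $\ch$, since the integral is unchanged both by conjugation of the bundle and by $k \mapsto -k$. The direct sum of the two operators is equivalent, by a constant unitary matrix, to a real symmetric operator $G$ on $\ell^2(\Z^d, \C^8)$ with $\ch(G) \ne 0$. We view $G$ as a periodic graph with real edge weights and a real potential.

\emph{Step 2: Drawing the graph in $\Z^d$.} Represent the vertices of $G$ by disjoint segments in $\R^d$ parallel to the first axis. Represent the edges by disjoint simple polygonal arcs, with pieces parallel to the axes, that meet the segments only at their own endpoints. Since $d \ge 3$, this can be done $\Z^d$-periodically and with rational corners and endpoints. Dilate by an integer $p$ so that all these points lie in $4\Z^d$. The resulting figure is a union of edges of the grid $4\Z^d$. Two lattice points on it are thus neighbors in $\Z^d$ only if they are neighbors along the figure.

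\emph{Step 3: The segments.} Define an operator $G'$ on the lattice points of the segments as follows. Consecutive sites $z_0, \ldots, z_{4r}$ of a segment are joined with weight $1$. The site $z_0$ carries the potential of the corresponding vertex of $G$, and the other sites carry zero. The endpoints of each arc are joined with the weight of the corresponding edge of $G$.

Eliminate all sites other than the $z_0$'s. Ordered by the parity of the index, with odd sites first, the eliminated block has the form $\left( \begin{smallmatrix} 0 & S \\ S^* & T(k) \end{smallmatrix} \right)$ with $S$ constant and invertible. It stays invertible as $T$ is deformed to zero, so its negative bundle is trivial. The equations at the odd sites force $\psi(z_{2l}) = (-1)^l \psi(z_0)$, and arcs are attached only at indices divisible by $4$. Hence the Schur complement is $G$, and $\ch(G') = \ch(G)$.

\emph{Step 4: The arcs.} Consider an arc with $n \ge 1$ interior sites, unit weights, and an invertible interior block $T$. Eliminating the interior joins the endpoints with weight $(-1)^n/\det T$, which can be given any non-zero real value by a choice of the interior potential. It also changes the potential at the endpoints, and we compensate for this in advance. In this way we obtain a periodic potential on the figure whose Schr\"odinger operator $G''$ has Schur complement $G'$. The eliminated block is a direct sum of finite matrices, so its negative bundle is trivial and $\ch(G'') = \ch(G')$.

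Finally, let $V$ be this potential on the figure and a large constant $\lambda$ elsewhere. The block off the figure is positive definite, and eliminating it leaves $G'' + O(1/\lambda)$. For large $\lambda$, the operator $H_V$ is therefore invertible, and $\ch(H_V) = \ch(G) \ne 0$.
\end{proof}

\end{document}
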